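\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\disc}{\mathrm{disc}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}

\title{On number fields ramified above a single prime}
\author{Claude}
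\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Introduction}

Consider a number field $E$, a finite set $S$ of places of $E$, and a place $u\in S$ lying above a prime number $p$. Write $E_S$ for the largest algebraic extension of $E$ in which only places of $S$ ramify, and embed it in $\overline{E_u}$. Following Chenevier \cite{Ch}, we study the property
\begin{equation*}
E_S \text{ has dense image in } \overline{E_u}. \tag{$P_{E,S,u}$}
\end{equation*}
It means that $\Gal(\overline{E_u}/E_u)\rightarrow \Gal(E_S/E)$ is injective, in other words that the decomposition group at $u$ is the whole local Galois group. The question of its validity is attributed to Greenberg.

The known cases all involve a second prime $\ell\neq p$. Chenevier \cite[thm. 1]{Ch} proved $P_{E,S,u}$ when $E$ is a CM field, $u$ is split over a place $v$ of the maximal totally real subfield, and $S$ consists of the places dividing $\ell v$. Chenevier and Clozel \cite[thm. 5.1]{CC} proved it for $E=\Q$ and $S=\{p,\ell,\infty\}$, which gives it for every $E$ once $S$ contains all the places dividing $p\ell\infty$ (see \cite[cor. 2.6]{Iv}, and \cite[rem. 5.3]{CC} for a variant over totally real fields). These authors use $\ell$-adic representations attached to automorphic forms on $\GL_n$ for all $n$, and the extensions they obtain are infinitely ramified at $\ell$. The problem of doing without $\ell$ is raised in \cite[\S 4.2]{Ch}, and again in the introduction of \cite{CC}. For maximal pro-$p$ quotients there are results of Kuz'min \cite{Ku}, Mukhamedov \cite{Mu} and Schmidt \cite{Sc} which do not require the places above $\ell$, but these do not detect tame inertia. To our knowledge, $P_{E,S,u}$ was not known for any triple in which all the finite places of $S$ divide $p$. We show that it holds for such $S$ as soon as $E$ is sufficiently large at one suitable prime.

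\begin{thm}\label{T1}
Let $p$ and $\ell$ be distinct primes such that the subgroup generated by $-1$ and $p$ is not dense in $\Z_\ell^*$. There is a finite extension $M/\Q_\ell$ with the following property. If $E$ is a number field whose completions above $\ell$ all contain $M$, and if $S$ is the set of places of $E$ dividing $p\infty$, then $P_{E,S,u}$ holds for every $u\mid p$.

Moreover, one of these fields $E$ is unramified over $\Q$ outside $\{p,\ell,\infty\}$.
\end{thm}

For any $p$, the hypothesis is satisfied by every prime $\ell\equiv 1 \bmod 4p$. Small examples are $(p,\ell)=(2,17),\,(3,13),\,(5,13),\,(7,2),\,(11,5)$. Nothing is required of $E$ at $p$, so that $S$ can be as small as possible:

\begin{cor}\label{C1}
Let $p$ be any prime.

(i) There is a CM field $E$ with a single place $u$ above $p$ such that $P_{E,\{u\},u}$ holds.

(ii) Every number field has a finite extension $E$, in which its places above $p$ split completely, such that $P_{E,S,u}$ holds for the set $S$ of places dividing $p\infty$ and every $u\mid p$.
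\end{cor}

Here is a consequence in which no base field appears.

\begin{cor}\label{C2}
For every prime $p$ there is a constant $c$ such that each finite extension of $\Q_p$ embeds in a $p$-adic completion of a number field $k$ for which the prime-to-$p$ part of $|\disc\, k|$ is at most $c^{[k:\Q]}$.
\end{cor}

Theorem \ref{T1} is deduced from the next statement, in which $\ell$ is arbitrary.

\begin{thm}\label{T2}
Let $p$ and $\ell$ be distinct primes, and let $F$ be a totally real number field with at least two places above $p$. There is a finite Galois extension $E/\Q$, unramified at the primes not dividing $p\,\ell\,\disc\, F$, such that $P_{E,S,u}$ holds for the set $S$ of places dividing $p\infty$ and every $u\mid p$.
\end{thm}

For the pairs $(p,\ell)$ of theorem \ref{T1}, we thus recover the theorem of Chenevier and Clozel with the extra information that finite ramification at $\ell$ is enough. The statement one would most like to have is $P_{\Q,\{p,\infty\},p}$. We do not prove it, for any $p$; what is missing is explained in \S\ref{Q}.

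\medskip

The proof runs as follows. A theorem of Kuz'min reduces the problem to the tame inertia group (\S\ref{wild}), and we detect tame inertia on coverings of curves. Pick two places $\p,\p'$ of $F$ above $p$. We use Shimura curves over $F$ which are Mumford curves at $\p$ and at the places above $\ell$, and whose level grows at $\p'$ (\S\ref{curves}). We fix once and for all a power $r$ of $\ell$, and we let the Galois group act on the $\mu_p$-torsors over the $\mu_r$-torsors over these curves. Above $\ell$, the $\mu_r$-torsors are glued from a finite list of pieces which does not depend on the level, and this bounds the local degrees (\S\ref{fields}). At $\p$, the dual graphs contain longer and longer cycles. Along such a cycle we place $h$ copies of the curve $\phi^r=x^p-x$, and we glue a $\mu_p$-torsor out of local equations of Artin--Schreier type (\S\ref{torsors}). Their coefficients have to solve a cyclic system $T_k^p=\kappa_k^p\,T_{k+1}$, whose solutions have valuations with $p^h-1$ in the denominator. This is the source of the tame ramification.

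Several of these ingredients have well known models. The passage from Kummer to Artin--Schreier equations is that of Sekiguchi, Oort and Suwa \cite{SOS}. The cyclic system is the one that describes Raynaud's group schemes \cite{Ra}. The idea of probing a $p$-adic curve through the degeneration of its $p$-coverings was suggested by the work of Tamagawa \cite{Ta} and Lepage \cite{Le} on resolution of nonsingularities.

\medskip

{\it Notations:} For a field $K$, we put $\G_K=\Gal(\overline K/K)$. If $K$ is local, $I_K\subset \G_K$ is the inertia group; its elements lying in the wild inertia group are called {\it wild}. For a finite place $w$ of $F$, we let $K_w$ be the unramified quadratic extension of $F_w$, $\TT_w$ the tree of $\PGL_2(F_w)$, with edges of length $1$, and $\Omega_w=\PP^1\smallsetminus\PP^1(F_w)$ Drinfeld's half-plane, which comes with a reduction map to $\TT_w$. We refer to \cite{FvP} for Mumford curves and for affinoid subsets of $\PP^1$. We recall in particular that if $V$ is the complement in $\PP^1$ of finitely many disjoint open discs with rational centres, then $\mathrm{Pic}\,V=0$, and every unit on $V$ is the product of a constant, of a rational function whose divisor is supported on the chosen centres, and of a function $1+\eta$ with $|\eta|<1$.

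\tableofcontents

\section{Some Shimura curves}\label{curves}

Until the end of \S\ref{proof}, we take $p$, $\ell$ and $F$ as in theorem \ref{T2}. We fix two distinct places $\p,\p'$ of $F$ above $p$ and a real place $\tau$.

\subsection{A tower of curves}
Let $B$ be the quaternion algebra over $F$ which is ramified at the real places other than $\tau$, at $\p$, at the places above $\ell$, and nowhere else, except at $\p'$ if this is needed for reasons of parity. Choose a maximal order $\OO_B$ and put $\widehat B=B\otimes_F\AAA_{F,f}$. For $n\geq 2$, let
$$U_n=\AAA_{F,f}^*\cdot\Big((1+p^n\OO_{B,\p'})\times\prod_{w\neq\p'}\OO_{B,w}^*\Big)\subset \widehat B^*.$$
We denote by $\Sh_n$ the canonical model over $F$ of the Shimura curve
$$B^*\backslash\big((\C\smallsetminus\R)\times \widehat B^*/U_n\big).$$
It is smooth and projective, but possibly not geometrically connected. We shall use the following known results.

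\begin{prop}\label{shimura}
(i) The curve $\Sh_n$ has a smooth projective model at each finite place not dividing $p\ell$.

(ii) Let $w$ be $\p$ or a place above $\ell$. Let $B'$ be the totally definite quaternion algebra obtained from $B$ by changing the invariants at $w$ and $\tau$, and identify $B'$ with $B$ at the other finite places. Then $\Sh_n\otimes K_w$ is a disjoint union of curves $\Gamma\backslash(\Omega_w\otimes K_w)$. Here $\Gamma$ is the image in $\PGL_2(F_w)$ of the group of those $b\in B'^*$ whose reduced norm has even valuation at $w$ and which lie, away from $w$, in $gU_ng^{-1}$. The element $g\in \widehat B^*$ depends on the component, and $g=1$ occurs.
\end{prop}

Assertion (i) is due to Morita \cite{Mo} and Carayol \cite{Ca}. They work with small compact levels, but $\Sh_n$ is the quotient of such a curve by a finite group, and a finite quotient of a smooth curve over a discrete valuation ring is smooth \cite[notes on chap. 8 and 10]{KM}. Assertion (ii) is the theorem of \v Cerednik and Drinfeld \cite{Ce}, \cite{Dr}; see \cite{Va} and \cite{BZ} for totally real fields. The uniformization is usually stated over the completed maximal unramified extension of $F_w$, with a descent datum twisted by a uniformizer of $B_w$. It is defined over $K_w$ here because the square of this uniformizer belongs to $U_n$.

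The groups $\Gamma$ are discrete and cocompact in $\PGL_2(F_w)$. They are torsion free, because they embed in the image of $1+p^2\OO_{B,\p'}$ in $B_{\p'}^*/F_{\p'}^*$, and an element of $1+p^2\OO_{B,\p'}$ with a central power is central, as one sees by taking logarithms. So $\Gamma$ acts freely on $\TT_w$, and $\Gamma\backslash\TT_w$ is a finite bipartite graph.

\subsection{Long cycles}\label{cycles}
Take now $w=\p$ and $g=1$. Let $\Gamma_n$ be the corresponding group, $X_n$ the corresponding component of $\Sh_n\otimes K_\p$, and $\GG_n=\Gamma_n\backslash\TT_\p$. This graph is connected and regular of degree $q+1$, where $q$ is the norm of $\p$.

The graphs $\GG_n$ are expanders, for the usual reason (cf. \cite{Lu}). Up to sign, an eigenvalue of the adjacency operator of $\GG_n$ is the Hecke eigenvalue at $\p$ of an automorphic representation of $B'^*$ with trivial central character. It is $\pm(q+1)$ if this representation has dimension $1$. Otherwise it has absolute value at most $q^{3/4}+q^{1/4}<q+1$, by the Jacquet--Langlands correspondence and \cite[thm. 9.3]{GJ}. Hence there is a constant $c_0>0$, independent of $n$, such that
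\begin{equation}\label{expansion}
\begin{array}{c}
\text{at least $c_0|A|$ edges leave any set $A$ of vertices of $\GG_n$}\\
\text{which contains at most half of the vertices.}
\end{array}
\end{equation}

Let $L=L_n$ be the least translation length on $\TT_\p$ of a nontrivial element of $\Gamma_n$, and choose $\gamma\in\Gamma_n$ with translation length $L$. Write $\TT(R)$ for the set of points of $\TT_\p$ at distance at most $R$ from the axis of $\gamma$. Let $N\subset\GG_n$ be the image of $\TT(9/2)$, and let $N'$ be the closure of its complement. The {\it ends} of $N$ are the images of the points at distance $9/2$ from the axis; they are midpoints of edges.

\begin{lemma}\label{graph}
The integer $L$ tends to infinity with $n$. For $n$ large, the map $\langle\gamma\rangle\backslash\TT(5)\rightarrow\GG_n$ is injective and $N'$ is connected.
\end{lemma}

\begin{proof}
The $\Gamma_n$ are normal in $\Gamma_2$, decreasing, and have trivial intersection. As $\Gamma_2$ has only finitely many conjugacy classes of bounded translation length, $L$ tends to infinity.

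Let $R$ be the largest integer with $4R<L$. Suppose that $t$ and $\beta t$ both lie in $\TT(R)$, with $\beta\in\Gamma_n$. After multiplying $\beta$ on the left by a power of $\gamma$, the distance from $t$ to $\beta t$ is at most $L/2+2R<L$, so that $\beta=1$. Thus $\langle\gamma\rangle\backslash\TT(R)$ embeds in $\GG_n$.

Assume $R\geq5$. Then $N$ has $L(q-1)q^4$ ends. Each connected component of $N'$ contains one of them, hence contains the image of the branch of $\TT(R)$ lying beyond that end, and so has at least $q^{R-5}$ vertices. If $N'$ is disconnected, one of its components contains at most half of the vertices of $\GG_n$, and (\ref{expansion}) gives $c_0q^{R-5}\leq L(q-1)q^4$. This is false for $L$ large.
\end{proof}

\section{Construction of some torsors}\label{torsors}

In this section we work over $\C_p$, the completion of $\overline{F_\p}$, with the valuation $v$ normalized by $v(F_\p^*)=\Z$. For a function $f$ on an affinoid, inequalities such as $v(f)>0$ are meant to hold at every point. We fix $\varpi\in\Q_p(\mu_p)$ with $\varpi^{p-1}=-p$, so that $v(\varpi)\geq 1/(p-1)$. We also fix, for the rest of the paper, a power $r$ of $\ell$ such that $r>4p^3$, and we put
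$$\epsilon=4p/r<1/p^2.$$

Let $\sigma\in I_{F_\p}$ and $T\in\C_p^*$. The residue class of $\sigma(T)/T$ depends only on $v(T)$ modulo $\Z$. This defines a character
$$\theta_\sigma:\Q/\Z\longrightarrow\Fpb^*,\qquad \theta_\sigma(v(T))=\overline{\sigma(T)/T},$$
and $\sigma$ is wild if and only if $\theta_\sigma(1/m)=1$ for all $m$ prime to $p$.

By a {\it pair} on a curve $X$ we mean a $\mu_r$-torsor $Y$ on $X$ together with a $\mu_p$-torsor $Z$ on $Y$. An isomorphism from $(Y,Z)$ to $(Y',Z')$ is an isomorphism of torsors $Y\rightarrow Y'$ under which $Z$ and $Z'$ have the same class in $H^1(Y,\mu_p)$. The object of this section is the following proposition.

\begin{prop}\label{main}
Let $n$ be large as in lemma \ref{graph}. Let $h\geq3$ be an integer with $p^h\equiv1\bmod r$, and let $(d_k)_{k\in\Z}$ be an $h$-periodic sequence with values in $\{1,2\}$ such that $d_0+\cdots+d_{h-1}=L$. There is a pair $(Y,Z)$ on $X_n\otimes\C_p$ with the following property: if $\sigma\in I_{F_\p}$ fixes $\varpi$ and the isomorphism class of $(Y,Z)$, then
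$$\theta_\sigma\Big(\frac{p^h}{p^h-1}\sum_{i=0}^{h-1}d_i\,p^{-i}\Big)=1.$$
\end{prop}

We write $X=X_n\otimes\C_p$ and $\GG=\GG_n$. For $H\subset\GG$, we denote by $X[H]$ the inverse image of $H$ under the reduction map. When $H$ is the midpoint of an edge, $X[H]$ is a {\it circle}, that is, it is given by $v(x)=\text{constant}$ for a suitable coordinate $x$.

\subsection{Two lemmas}
The {\it star} of a vertex is the union of the closed half-edges issuing from it. Let $H\subset\GG$ be a union of stars. A {\it flow} on $H$ is a function with values in $\Z/r$ on the oriented edges meeting $H$, which changes sign with the orientation, and whose values on the edges leaving any given vertex of $H$ have sum zero. A unit $f$ on $X[H]$ has a flow, given by the slopes of $v(f)$ along the edges.

\begin{lemma}\label{flows}
If $H$ is a tree, taking flows identifies $H^1(X[H],\mu_r)$ with the group of flows on $H$. In particular, a $\mu_r$-torsor on $X$ has a flow on $\GG$. Every flow on $\GG$ arises in this way.
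\end{lemma}

\begin{proof}
If $H$ is a tree, $X[H]$ is the complement in $\PP^1$ of one open disc for each end of $H$. Constants and functions $1+\eta$ with $v(\eta)>0$ are $r$-th powers, since $p\nmid r$. The first assertion follows by Kummer theory from the description of the units recalled in the introduction. In the same way, a $\mu_r$-torsor on a circle is determined by one slope in $\Z/r$. Given a flow on $\GG$, the torsors that it defines over the stars are therefore isomorphic over the circles where two stars meet. There are no triple intersections, so they can be glued, and the result is algebraic by rigid GAGA.
\end{proof}

\begin{lemma}\label{AS}
Let $a$ and $a'$ be functions on a reduced affinoid over $\C_p$.

(i) If $v(a)>0$, then $1+\varpi^pa$ is a $p$-th power.

(ii) If $v(a)\geq-\epsilon$ and $v(a'-a^p)>0$, then $1+\varpi^pa$ and $1+\varpi^pa'$ are units whose quotient is a $p$-th power.

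(iii) Let $\HH$ be a valued extension of $\C_p$, $\phi\in\HH$ an element of valuation $0$, and $T\in\C_p$ such that $v(T)<0<v(\varpi^pT)$. If $1+\varpi^pT\phi$ is a $p$-th power in $\HH$, then the residue class of $\phi$ is a $p$-th power.
\end{lemma}

\begin{proof}
Part (i) is the convergence of the binomial series. For the others, we use the identity
\begin{equation}\label{binomial}
(1+\varpi b)^p=1+\varpi^p\Big(b^p-b+\sum_{i=2}^{p-1}\binom pi\varpi^{i-p}b^i\Big),
\end{equation}
in which the $i$-th term of the sum has valuation $(i-1)v(\varpi)+i\,v(b)$.

(ii) We have $v(\varpi)>p\epsilon$ and $p\,v(\varpi)>(p+1)\epsilon$. So $1+\varpi a$, $1+\varpi^pa$ and $1+\varpi^pa'$ are units of valuation $0$. By (\ref{binomial}), $(1+\varpi a)^p=1+\varpi^p(a^p-a+\eta)$ with $v(\eta)>0$, and then
$$(1+\varpi^pa)(1+\varpi a)^p=1+\varpi^p(a^p+\eta'),\qquad v(\eta')>0.$$
By (i), the quotient of this function by $1+\varpi^pa'$ is a $p$-th power.

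(iii) Write $1+\varpi^pT\phi=(1+\varpi b)^p$. Reduction modulo the maximal ideal shows that $v(\varpi b)>0$. Hence every term other than $b^p$ inside the bracket of (\ref{binomial}) has valuation at least $v(b)$. As $v(T\phi)<0$, we get $v(b)<0$ and $v(T\phi-b^p)>v(T)$. So $\phi$ has the same residue class as $(b/T^{1/p})^p$.
\end{proof}

\subsection{The $\mu_r$-torsor}\label{Y}
Choose a coordinate $z$ on $\PP^1$, defined over $F_\p$, in which $\gamma(z)=Qz$ with $v(Q)=L$. The axis of $\gamma$ is then parametrized by the {\it height} $v(z)$, and its vertices are the points of integral height. By the height of any point of $\TT_\p$ we mean that of its projection to the axis.

Define integers $s_k$ by $s_0=0$ and $s_{k+1}=s_k+d_k$, and choose $c_k\in F_\p^*$ with $v(c_k)=s_k$ and $c_{k+h}=Qc_k$. Let $N_k\subset N$ be the image of the part of $\TT(9/2)$ where the height lies in $[s_{k-1}+\frac12,\,s_k+\frac12]$. It is a tree and a union of stars. We put
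$$V_k=X[N_k],\qquad x_k=z/c_k,\qquad f_k=x_k^p-x_k.$$
By lemma \ref{graph}, $x_k$ and $f_k$ are well defined functions on $V_k$, and all these objects depend only on $k\in\Z/h$. The zeros of $f_k$ are rational over $F_\p$, so $f_k$ is a unit on $V_k$. As $v(x_k)\geq-3/2$ on $V_k$, we have
\begin{equation}\label{boundf}
v(f_k)\geq-3p/2.
\end{equation}
The affinoids $V_k$ and $X[N']$ cover $X$, and there are no triple intersections. The nonempty intersections of two of them are the circles $A_k=V_k\cap V_{k+1}$ and the unions of circles lying over ends of $N$.

On $A_k$ we have $v(x_k)=1/2$ and $v(x_{k+1})=1/2-d_k\leq-1/2$. Writing $f_k=-x_k(1-x_k^{p-1})$ and $f_{k+1}=x_{k+1}^p(1-x_{k+1}^{1-p})$, we find that on $A_k$
\begin{equation}\label{ff}
f_{k+1}=(-c_k/c_{k+1})^p\,f_k^p\,(1+\eta),\qquad v(\eta)\geq1/2.
\end{equation}
Let $j_k=p^{-k}\in(\Z/r)^*$; this depends only on $k\in\Z/h$, because $p^h\equiv1\bmod r$. By (\ref{ff}), the flows of the functions $f_k^{j_k}$ on the $N_k$ fit together into a flow on $N$. Summing the relations at the vertices of $N$, we see that its outgoing values at the ends of $N$ have sum zero. Since $N'$ is connected, these values can be routed along a spanning tree of $N'$, and so the flow extends to $\GG$. We let $Y$ be a $\mu_r$-torsor on $X$ with this extended flow (lemma \ref{flows}).

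Let $Y_k$ be the part of $Y$ over $V_k$. It is the Kummer torsor of $f_k^{j_k}$. As $j_k$ is prime to $r$, it is obtained from $V_k$ by adjoining a function $\phi_k$ with
$$\phi_k^r=f_k.$$
The slope of $f_k$ on $A_k$ is $1$, so the part of $Y$ over $A_k$ is connected, and so is $Y_k$. Taking $r$-th roots in (\ref{ff}), we conclude that over $A_k$
\begin{equation}\label{phiphi}
\phi_{k+1}=(\kappa_k\phi_k)^p(1+\eta_k),\qquad v(\eta_k)\geq1/2,
\end{equation}
for some constant $\kappa_k\in\C_p^*$ with $v(\kappa_k)=-d_k/r$.

\subsection{The $\mu_p$-torsor}\label{Z}
Choose $T_k\in\C_p^*$, for $k\in\Z/h$, such that
\begin{equation}\label{cyclic}
T_k^p=\kappa_k^p\,T_{k+1}\qquad\text{for all }k.
\end{equation}
This amounts to choosing for $T_0$ a $(p^h-1)$-th root of a nonzero constant. Put $\delta_k=-r\,v(T_k)$. Then $\delta_k=d_k+\delta_{k+1}/p$, whence
\begin{equation}\label{delta}
\delta_k=\sum_{i\geq0}d_{k+i}\,p^{-i}=\frac{p^h}{p^h-1}\sum_{i=0}^{h-1}d_{k+i}\,p^{-i},\qquad 0<\delta_k\leq4.
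\end{equation}
On $Y_k$, define
$$a_k=T_k\phi_k,\qquad g_k=1+\varpi^pa_k.$$
By (\ref{boundf}) and (\ref{delta}), $v(a_k)\geq-(4+3p/2)/r\geq-\epsilon$. In particular $g_k$ is a unit.

\begin{lemma}\label{glue}
(i) Over $A_k$, the function $g_{k+1}/g_k$ is a $p$-th power.

(ii) Let $t$ be an end of $N$ lying in $N_k$. Over the circle $X[t]$, the function $g_k$ is a $p$-th power.
\end{lemma}

\begin{proof}
(i) By (\ref{phiphi}) and (\ref{cyclic}), $a_{k+1}=a_k^p(1+\eta_k)$ over $A_k$. Thus $v(a_{k+1}-a_k^p)\geq1/2-p\epsilon>0$, and lemma \ref{AS} (ii) applies.

(ii) The circle $X[t]$ is given by $v(z-z_0)=v(z_0)+9/2$ for some $z_0\in F_\p^*$. Consider the open disc $D\subset\PP^1$ defined by $v(z-z_0)>v(z_0)+4$, and view $f_k$ as a polynomial in $z$.

Suppose first that $D$ contains a zero of $f_k$. This zero is $\zeta c_k$ with $\zeta^{p-1}=1$. Being rational over $F_\p$, it satisfies $v(\zeta c_k-z_0)\geq v(z_0)+5$. Therefore $v(f_k)=v(x_k-\zeta)=9/2$ on $X[t]$. So $v(a_k)=(9/2-\delta_k)/r>0$ over $X[t]$, and we apply lemma \ref{AS} (i).

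Suppose next that $f_k$ has no zero in $D$. Then $f_k=f_k(z_0)(1+\eta)$, where $\eta(z_0)=0$ and $v(\eta)>0$ on $D$. Hence $v(\eta)\geq1/2$ on $X[t]$. On each connected component of the part of $Y$ over $X[t]$, we thus have $a_k=c\,(1+\eta')$, where $c$ is a constant with $v(c)\geq-\epsilon$ and $v(\eta')\geq1/2$. So $g_k$ is the product of the constant $1+\varpi^pc$ and of a function $1+\varpi^p\eta''$ with $v(\eta'')\geq1/2-\epsilon>0$. Both factors are $p$-th powers.
\end{proof}

Consider the Kummer $\mu_p$-torsor of $g_k$ on each $Y_k$, and the trivial torsor on the part of $Y$ over $X[N']$. By lemma \ref{glue}, these torsors are isomorphic on the double intersections, and there are no triple ones. They glue to a $\mu_p$-torsor $Z$ on $Y$, which is algebraic by rigid GAGA.

\subsection{The action of inertia}
We now prove proposition \ref{main} for the pair $(Y,Z)$ just constructed. Let $\sigma$ be as in the statement. As $K_\p/F_\p$ is unramified, $\sigma$ acts semilinearly on $X$, through its natural action on $\Omega_\p\otimes\C_p$. It preserves $V_0$ and fixes the function $x_0$. By assumption it lifts to a semilinear automorphism of $Y$, still denoted by $\sigma$, which preserves the class of $Z$. In particular $\sigma(g_0)/g_0$ is a $p$-th power on $Y_0$.

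Since $\sigma(f_0)=f_0$ and $Y_0$ is connected, $\sigma(\phi_0)=\zeta\phi_0$ for some $\zeta\in\mu_r$. Therefore
$$\sigma(g_0)/g_0=1+\varpi^p\,T\,\phi_0/g_0,\qquad\text{where }T=\zeta\,\sigma(T_0)-T_0.$$
The ring of functions on $V_0$ maps to the completion of $\C_p(x_0)$ for the Gauss valuation. Let $\HH$ be the field obtained by adjoining $\phi_0$ to this completion. Its residue field is the separable extension of $\Fpb(\bar x)$ generated by an element $\bar\phi$ with $\bar\phi^{\,r}=\bar x^p-\bar x$, and $\bar\phi$ is the residue class of $\phi_0/g_0$. It is not a $p$-th power, since $d(\bar\phi^{\,r})=-d\bar x\neq0$.

As $v(T_0)<0<v(\varpi^pT_0)$, lemma \ref{AS} (iii) shows that $v(T)\neq v(T_0)$. This means that $\sigma(T_0)/T_0$ has the same residue class as $\zeta^{-1}$. Raising to the $r$-th power gives $\theta_\sigma(\delta_0)=1$. In view of (\ref{delta}), proposition \ref{main} is proved. \qed

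\section{Proof of the theorems}\label{proof}

\subsection{Construction of number fields}\label{fields}
Let $\SSS_n$ be the set of isomorphism classes of pairs on $\Sh_n\otimes\overline F$. It is finite, it does not change if $\overline F$ is replaced by a larger algebraically closed field, and $\G_F$ acts on it continuously. Let $\FF$ be the smallest Galois extension of $F$ which contains $\mu_{p^2}$ and is such that $\G_\FF$ acts trivially on $\SSS_n$ for all $n\geq2$.

\begin{prop}\label{field}
(i) The extension $\FF/F$ is unramified at the finite places not dividing $p\ell$.

(ii) Its decomposition groups at the places above $\ell$ are finite.

(iii) Every element of $I_{F_\p}$ acting trivially on $\FF$ is wild.
\end{prop}

\begin{proof}
(i) Let $w\nmid p\ell$, and take a smooth projective model of $\Sh_n$ over the ring of integers of the maximal unramified extension of $F_w$ (proposition \ref{shimura} (i)). By smooth and proper base change, any $\mu_r$-torsor on $\Sh_n\otimes\overline{F_w}$ comes from a torsor on this model. The latter torsor is again smooth and proper, so any $\mu_p$-torsor on its geometric generic fibre comes from it as well. Thus every pair is defined over the maximal unramified extension of $F_w$.

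(ii) Let $w\mid\ell$. We must find a finite extension of $F_w$, independent of $n$, whose Galois group fixes every pair on $\Sh_n$. Put $K=K_w(\mu_{rp})$. By proposition \ref{shimura} (ii), it is enough to consider pairs on a curve $X=\Gamma\backslash(\Omega_w\otimes K)$, and to obtain an extension which does not depend on $\Gamma$.

Let $K_1$ be the finite extension of $K$ generated by the $r$-th roots of all elements of $K$. The Jacobian of $X$ is the quotient of a split torus by a lattice of $K$-rational points, so its $r$-torsion is rational over $K_1$. Moreover $X(K_1)\neq\emptyset$, because $\Omega_w(K_w)\neq\emptyset$. It follows that every $\mu_r$-torsor $Y$ on $X\otimes\overline K$ has a model over $K_1$. We fix such a model.

Let $V\subset\Omega_w\otimes K_1$ be the affinoid lying over a fixed closed edge of $\TT_w$. We claim that the restriction map
$$H^1(\Omega_w\otimes K_1,\mu_r)\longrightarrow H^1(V,\mu_r)$$
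has finite image. Let $V'\supset V$ be the affinoid over the set of points at distance at most $R$ from that edge, for an integer $R$, and let $y\in V(K_1)$. A $\mu_r$-torsor on $V'$ is the Kummer torsor of a unit $c\,f\,(1+\eta)$, where $c\in K_1^*$, the rational function $f$ belongs to a fixed finitely generated group, $|\eta|<1$ on $V'$, and $\eta(y)=0$. Apply the Schwarz lemma to each term of the Mittag-Leffler decomposition of $\eta$. It gives $|\eta|\leq|\pi|^R$ on $V$, where $\pi$ is a uniformizer of $F_w$. If $R$ has been chosen large enough, $1+\eta$ is therefore an $r$-th power on $V$. As $K_1^*/K_1^{*r}$ is finite, the claim follows.

Let $W_1,\dots,W_s$ be the $\mu_r$-torsors on $V$ representing this finite image. They do not depend on $\Gamma$ or on $Y$. Since $p\neq\ell$, the groups $H^1(W_i\otimes\C_\ell,\mu_p)$ are finite \cite[\S5]{Be}. Choose a finite extension $K_2/K_1$ such that $\G_{K_2}$ acts trivially on these groups, and also on the connected components of the parts of the $W_i\otimes\C_\ell$ lying over the two endpoints of the edge.

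The graph $\Gamma\backslash\TT_w$ has no loops, and $\PGL_2(F_w)$ is transitive on the edges of $\TT_w$. So the part $Y_e$ of $Y$ lying over a closed edge $e$ of this graph is isomorphic over $K_1$ to one of the $W_i$, and two distinct $Y_e$ meet only over endpoints. The covering of $Y$ by the $Y_e$ gives an exact sequence of $\G_{K_2}$-modules
$$0\longrightarrow\check H^1\longrightarrow H^1(Y\otimes\C_\ell,\mu_p)\longrightarrow\prod_eH^1(Y_e\otimes\C_\ell,\mu_p),$$
where $\check H^1$ is a subquotient of $\prod_{e\neq e'}H^0((Y_e\cap Y_{e'})\otimes\C_\ell,\mu_p)$. The action is trivial on the two outer terms. On the middle term it therefore factors through an abelian group of exponent $p$. Hence the maximal abelian extension of $K_2$ of exponent $p$, which is finite over $F_w$, has the required property.

(iii) Let $\sigma\in I_{F_\p}$ act trivially on $\FF$. It fixes $\varpi$. It also fixes the class of every pair on $X_n\otimes\C_p$, since such a pair can be extended trivially to the other components of $\Sh_n$. Let $m$ be prime to $p$, and let $h_0$ be the order of $p$ modulo $rm(p-1)$. Take $n$ so large that lemma \ref{graph} applies and that some multiple $h\geq3$ of $h_0$ satisfies $L/2<h<L$.

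A sequence of $h$ terms in $\{1,2\}$ with sum $L$ then contains both values. So there are two such sequences which begin with $(d_0,d_1)=(2,1)$ and $(d_0,d_1)=(1,2)$ respectively, and which agree afterwards. Applying proposition \ref{main} to both and subtracting, we obtain
$$\theta_\sigma\Big(\frac{p^{h-1}(p-1)}{p^h-1}\Big)=1.$$
The argument has order $(p^h-1)/(p-1)$ in $\Q/\Z$, which is a multiple of $m$. Hence $\theta_\sigma(1/m)=1$. As $m$ is arbitrary, $\sigma$ is wild.
\end{proof}

\subsection{From tame inertia to the whole local group}\label{wild}
We use the following case of a theorem of Kuz'min (\cite{Ku}, \cite[10.8.4]{NSW}).

\medskip
\noindent{\bf Theorem} (Kuz'min). {\it Let $k$ be a totally imaginary number field containing $\mu_p$, and let $k'$ be its maximal pro-$p$ extension unramified outside $p$. Assume that no place above $p$ has an open decomposition group in $\Gal(k'/k)$. Then, for each $w\mid p$, the field $k_w\cdot k'$ is the maximal pro-$p$ extension of $k_w$.}
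\medskip

The next lemma is a formal consequence, and is surely known to specialists (cf. \cite[chap. X, \S\S8--9]{NSW}). Its first step is that of \cite[lemma 4]{Ch}.

\begin{lemma}\label{reduction}
Let $E$ be a number field, $S$ a set of places containing those above $p\infty$, and $u\mid p$. Let $\NN$ be the kernel of $\G_{E_u}\rightarrow\Gal(E_S/E)$. If every element of $\NN\cap I_{E_u}$ is wild, then $\NN=1$.
\end{lemma}

\begin{proof}
The commutators of $\NN$ with $I_{E_u}$ lie in $\NN\cap I_{E_u}$. So $\NN$ acts trivially on the tame inertia group, that is, on the roots of unity of order prime to $p$. Thus $\NN\subset I_{E_u}$, and $\NN$ is a pro-$p$ group.

Suppose that $\NN\neq1$. Then its fixed field $E_u\cdot E_S$ has a cyclic extension of degree $p$. For every sufficiently large number field $k$ with $E\subset k\subset E_S$, this extension comes from a cyclic extension of degree $p$ of the completion of $k$. We shall get a contradiction by checking that Kuz'min's theorem applies to all large $k$.

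Choose $a\geq2$ such that the class number of $\Q(\mu_{p^a})$ exceeds $2$ (\cite[thm. 4.20]{Wa}), and let $k_0$ be the Hilbert class field of $\Q(\mu_{p^a})$. We have $k_0\subset E_S$. The prime of $\Q(\mu_{p^a})$ above $p$ is principal, so it splits completely in $k_0$. If $k\supset k_0$, it follows that $[k_w:\Q_p]<\frac12[k:\Q]$ for every $w\mid p$. By class field theory, $\Gal(k'/k)$ has a quotient which is a free $\Z_p$-module of rank $\frac12[k:\Q]+1$, and the image of the decomposition group of $w$ in this quotient has rank at most $[k_w:\Q_p]+1$. So no such decomposition group is open. As $k'\subset E_S$, Kuz'min's theorem gives the contradiction.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of theorem \ref{T2}]
Let $\widetilde\FF$ be the Galois closure of $\FF$ over $\Q$. It is the compositum of finitely many conjugates of $\FF$. By proposition \ref{field} (i) and (ii), it is unramified at the primes not dividing $p\,\ell\,\disc\,F$, and its inertia groups at all primes other than $p$ are finite. We can therefore choose a finite Galois extension $E/\Q$, with $F(\mu_{p^2})\subset E\subset\widetilde\FF$, such that these inertia groups inject into $\Gal(E/\Q)$. Then $\widetilde\FF\subset E_S$, where $S$ is the set of places dividing $p\infty$.

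If $u$ lies above $\p$, proposition \ref{field} (iii) and lemma \ref{reduction} show that $P_{E,S,u}$ holds. The other places above $p$ are conjugate to $u$ under $\Gal(E/\Q)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{T1}]
The maximal totally real subfield of $\Q(\mu_{\ell^\infty})$ has Galois group $\Z_\ell^*/\{\pm1\}$, and the decomposition group at $p$ is topologically generated by $p$. By hypothesis, this field thus has a subfield $F$ of finite degree with at least two places above $p$. Let $E'$ be the field given by theorem \ref{T2} for this $F$. It is Galois over $\Q$ and unramified outside $\{p,\ell,\infty\}$. Let $M$ be its completion at a place above $\ell$, and let $S'$ be its set of places dividing $p\infty$.

If all the completions of $E$ above $\ell$ contain $M$, then $E\cdot E'$ is unramified over $E$ outside $S$. Hence $E_S$ contains $E'_{S'}$, which has dense image under every embedding into $\overline{\Q_p}$. The last assertion of the theorem is obtained by taking $E=E'$.
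\end{proof}

\begin{proof}[Proof of the corollaries]
Fix a prime $\ell\equiv1\bmod4p$ and let $M$ be as in theorem \ref{T1}. By Krasner's lemma and weak approximation, a number field has an extension of degree $d$ with any prescribed \'etale algebras of degree $d$ as completions at finitely many places. This gives corollary \ref{C1} (ii). It also gives a totally real field $E^+$ in which $p$ is totally ramified and such that $E^+\otimes\Q_\ell\simeq M$. The compositum of $E^+$ with an imaginary quadratic field in which $p$ is inert is a CM field with one place above $p$. It has no real place, so it satisfies corollary \ref{C1} (i).

For corollary \ref{C2}, fix a field $E$ as in theorem \ref{T1} and take $c=|\disc\,E|^{1/[E:\Q]}$. If $k$ is a finite extension of $E$ inside $E_S$, the prime-to-$p$ part of $|\disc\,k|$ divides $|\disc\,E|^{[k:E]}=c^{[k:\Q]}$.
\end{proof}

\section{The case $E=\Q$}\label{Q}

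Property $P_{\Q,\{p,\infty\},p}$ would imply the conclusions of theorems \ref{T1} and \ref{T2} without any condition at $\ell$, and it remains open. Since the tame inertia group of $\Q_p$ is $\prod_{\ell\neq p}\Z_\ell(1)$, lemma \ref{reduction} shows that it is equivalent to the following statement:

\medskip
\noindent{\it For every integer $m$ prime to $p$, there is a Galois number field unramified outside $\{p,\infty\}$ whose ramification index at $p$ is divisible by $m$.}
\medskip

Proposition \ref{field} provides such fields if one allows an amount of ramification away from $p$ which does not depend on $m$. Our construction cannot reduce this amount to zero. Indeed, the Weil pairing on $H^1(\Sh_n\otimes\overline F,\mu_r)$ shows that $\FF$ contains $\mu_r$, so that $\ell$ ramifies in $\FF$. Nor can the $\mu_r$-torsors be replaced by coverings whose group is a $p$-group. If a Galois group acts trivially on $H^1(X,\Z/p)$, it acts on the maximal pro-$p$ quotient of the fundamental group of $X$ through a pro-$p$ group, and so such coverings create no new tame inertia. To reach $E=\Q$ along these lines, one would need a large supply of coverings of degree prime to $p$ which have good reduction at every prime other than $p$.

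\end{document}
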